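\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{corr}{Corollary}[section]
\newtheorem*{conj}{Conjecture}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\scal}{\operatorname{scal}}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sn}{\mathsf{n}}
\newcommand{\sd}{\mathsf{d}}

\title[On Branson's conjecture]{On Branson's conjecture on the determinant of the conformal Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}

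\begin{document}

\begin{abstract}
Branson conjectured that, on every sphere of even dimension, the round metric extremizes the determinant of the conformal Laplacian among conformal metrics of the same volume. This is known in dimensions two, four and six. We prove that it is false in infinitely many even dimensions. In these dimensions, the determinant takes all positive values on the metrics of fixed volume in any positive conformal class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

The conformal Laplacian of a closed Riemannian manifold $(M,g)$ of even dimension $n=2N$ is the operator
$$
Y(g)=-\Delta_g+\frac{n-2}{4(n-1)}\scal(g).
$$
It obeys the law $Y(e^{2\varphi}g)=e^{-(N+1)\varphi}\,Y(g)\,e^{(N-1)\varphi}$. We call the conformal class {\em positive} if $Y(g)>0$, and we then set $\det Y(g)=e^{-\zeta'(0)}$, where $\zeta(s)=\Tr Y(g)^{-s}$. The determinant is not a local quantity, but its conformal variation is. If $a_n(g)$ is the constant term in the short-time expansion of the heat kernel on the diagonal, then
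\begin{equation}\label{polyakov}
\frac{d}{du}\Big|_{u=0}\log\det Y(e^{2u\varphi}g)=-2\int_M\varphi\,a_n(g)\,vol(g)
\end{equation}
(see \cite{BO}).

The integrated versions of \eqref{polyakov}, known as Polyakov formulas, are the origin of Branson's $Q$-curvature. On the spheres of dimension $n\le 6$, they express the change of $\log\det Y$ as a multiple of
\begin{equation}\label{Qterm}
\int\varphi\,\big(Q_n(g)\,vol(g)+Q_n(\hat g)\,vol(\hat g)\big),\qquad \hat g=e^{2\varphi}g,
\end{equation}
plus the change of the integral of a curvature invariant. The first term is controlled by Beckner's inequality \cite{Be}, and the second by sharp Sobolev inequalities and related positivity results. This pattern led to the following conjecture (see \cite{B95}, \cite{B05}, \cite{BG}).

\begin{conj}[Branson]
Let $n$ be even. Among the metrics on $S^n$ which are conformal to the round metric and have the same volume, $(-1)^{n/2}\det Y$ is minimized exactly by the round metric and its images under conformal diffeomorphisms.
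\end{conj}

The case $n=2$, in which the zero eigenvalue is omitted, is due to Onofri \cite{On} and to Osgood, Phillips and Sarnak \cite{OPS}. Branson, Chang and Yang \cite{BCY} proved the case $n=4$, and Branson \cite{B95} the case $n=6$. For local extremality in higher dimensions see \cite{Mo}, \cite{MO} and the work of Okikiolu cited there. The determinant of the Paneitz operator is known to behave differently already on $S^4$ (see \cite{GM}).

A first obstacle in dimension eight is the complexity of $Q_8$. Juhl \cite{J8} described $Q_8$ by a recursive formula, and later treated all orders \cite{J13}; see \cite{CG} for a survey. The terms which accompany \eqref{Qterm} remained out of reach, and to our knowledge the conjecture has not been decided in any dimension $n\ge 8$. Our main result shows that the pattern of the low dimensions does not persist.

\begin{thm}\label{main}
There are infinitely many even $n$ with the following property. In every positive conformal class on a closed manifold of dimension $n$, the function $\det Y$ takes all values in $(0,\infty)$ on the metrics of any fixed volume.
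\end{thm}

\begin{corr}
Branson's conjecture for the conformal Laplacian is false in infinitely many even dimensions.
\end{corr}

The proof does not identify these dimensions. In particular, it leaves the case $n=8$ open.

Theorem \ref{main} follows from a statement about a single explicit function. For a smooth function $V$ on $\R^d$, consider the expansion
$$
e^{t\Delta-V}(x,x)\sim(4\pi t)^{-d/2}e^{-V(x)}\sum_{N\ge0}t^Ne_N[V](x),\qquad t\to0.
$$
For $N\ge 1$, the coefficient $e_N[V]$ is a polynomial in the derivatives of $V$ of positive order, with $2N$ derivatives in each term. Its form does not depend on $d$. For $V>0$ we define
\begin{equation}\label{LN}
L_N[V]=\int_0^\infty e^{-\tau V}e_N[\tau V]\,\frac{d\tau}{\tau}.
\end{equation}
This is a polynomial in the derivatives of $\log V$, again with $2N$ derivatives in each term. It is the part of order $2N$ of the derivative expansion of $-\log\det(-\Delta+V)$, which physicists know as a dilaton effective action (see \cite{EO}).

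\begin{thm}\label{flat}
Let
\begin{equation}\label{V}
V(\rho)=\rho+c+\frac{B}{(1+\rho)^2},\qquad c=0.785,\quad B=0.1016955.
\end{equation}
For even $p\ge4$ and even $q\ge2$, put $2N=p+q$ and
$$
\Phi_{p,q}=(-1)^N\int_{\R^p}L_N\big[V(|x|^2)\big]\,dx.
$$
Then there are infinitely many $q$ such that $\Phi_{p,q}<0$ for some $p$.
\end{thm}

The integrand is $O(|x|^{-2N})$, so the integral converges. We collect the numbers $\Phi_{p,q}$, with positive weights, in a power series $\cF(y)$. We then show that $\cF$ is analytic along the real interval $[0,2.921)$, whereas a non-real zero of $V$ forces its radius of convergence to be at most $2.9205$. By Pringsheim's theorem, the coefficients cannot be eventually non-negative.

The tools are classical. We use a trace identity of Buslaev--Faddeev type \cite{BF}, whose main term is a relative entropy as in the sum rules of Killip and Simon \cite{KS}. We combine it with Regge's complex angular momenta \cite{Re} and the complex WKB method \cite{Ol}.

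Section \ref{s-main} deduces Theorem \ref{main} from Theorem \ref{flat}, and Section \ref{s-trace} establishes the trace formula. In Section \ref{s-flat}, we reduce Theorem \ref{flat} to two propositions on analytic continuation, which are proved in Sections \ref{s-real} and \ref{s-complex}. Section \ref{s-final} discusses what remains open.

\section{Proof of Theorem \ref{main}}\label{s-main}

Let $n=2N$, and let $g_0$ be the Euclidean metric on $\R^n$. For $\varphi\in C_0^\infty(\R^n)$, we set
$$
\Lambda(\varphi)=-2\int_0^1\!\!\int_{\R^n}\varphi\,(a_n\,vol)(e^{2u\varphi}g_0)\,du.
$$

\begin{lemm}\label{dilaton}
$\Lambda(\varphi)=(4\pi)^{-N}\int_{\R^n}L_N[e^{2\varphi}]\,dx$.
\end{lemm}

\begin{proof}
In this proof, $V=e^{2\varphi}$. The operator $(Y(Vg_0)+\lambda)^{-1}$ is conjugate, by a multiplication operator, to $(-\Delta+\lambda V)^{-1}V$. After $N$ differentiations in $\lambda$, both kernels have expansions on the diagonal as $\lambda\to\infty$. These are the termwise Laplace transforms of the heat expansions. Comparing the terms which come from $\lambda^{-1}$, we find
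$$
(a_n\,vol)(Vg_0)=(4\pi)^{-N}V\Big(\int_0^\infty e^{-\tau V}e_N[\tau V]\,d\tau\Big)dx.
$$
By Duhamel's formula, the variation of $\int e^{-\tau V}e_N[\tau V]\,dx$ in the direction $\dot V$ is $-\tau\int\dot V e^{-\tau V}e_N[\tau V]\,dx$. Hence both sides of the assertion have the same derivative along $u\varphi$. Both vanish at $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\Phi_{p,q}<0$ and $n=p+q$. We first show that $\Lambda$ takes both signs. Choose a smooth function $\chi$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$, and put
$$
\varphi_L(x)=\tfrac12\chi(|x|/L)\log\big(V(|x|^2)/L^2\big),\qquad x\in\R^p.
$$
Then $(-1)^N\int L_N[e^{2\varphi_L}]\,dx=\Phi_{p,q}+O(L^{-q})$. We fix $L$ so that this is negative. For $\varphi(x,x')=\varphi_L(x)\chi(|x'|-L')$ on $\R^p\times\R^q$, the region $|x'|\le L'$ contributes a negative multiple of $L'^q$ to $(-1)^N\Lambda(\varphi)$, and the rest contributes $O(L'^{q-1})$. Thus $(-1)^N\Lambda(\varphi)<0$ for large $L'$. On the other hand, Duhamel's formula gives
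$$
(-1)^N\Lambda(u\varphi)=(4\pi)^{-N}\frac{2\,N!}{(2N+1)!}\,u^2\int\varphi\,(-\Delta)^N\varphi\,dx+O(u^3),
$$
which is positive for small $u\neq0$.

Now let $g$ lie in a positive conformal class, and transplant $\varphi(x/\eta)$ to $M$ by normal coordinates. The density $a_n\,vol$ is local and scale invariant. So, by \eqref{polyakov}, this conformal change alters $\log\det Y$ by an amount which tends to $\Lambda(\varphi)$ as $\eta\to0$. The change of the volume tends to $0$. By iteration, we can send $\log\det Y$ to $+\infty$ or to $-\infty$ while the volume changes by a factor between $1/2$ and $2$. Restoring the volume by a constant rescaling alters $\log\det Y$ by a bounded amount. Since the metrics of fixed volume in the class form a connected set, all values occur.
\end{proof}

\section{A trace formula}\label{s-trace}

From now on, $V$ is the function \eqref{V}. Since
$$
(1+\rho)^2V(\rho)=(\rho+1.405)(\rho^2+1.38\rho+0.6311),
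$$
it vanishes at $\rho_0=-0.69+i\sqrt{0.155}$, and $V'(\rho_0)=3-0.43/(1+\rho_0)$. We fix
$$
\epsilon=0.135,\qquad \gamma=\pi-\epsilon,\qquad \vartheta=\pi+\epsilon,\qquad y_*=2.921.
$$
These numbers are chosen so that
\begin{equation}\label{numbers}
\epsilon_0:=\tfrac12\arg V'(\rho_0)=0.1332\ldots<\epsilon,\qquad
\vartheta|\rho_0|^{1/2}=2.9204\ldots<y_*.
\end{equation}
We write $V=\rho+V_0$. As $B/c<\sin 8^\circ$, we have
\begin{equation}\label{eight}
|\arg(V_0(\rho)+s)|<8^\circ\qquad\text{for }\Re\rho\ge0,\ s\ge0.
\end{equation}
The letters $C$ and $\delta$ denote large and small positive constants, which may change.

\subsection*{The radial equation}
Let $\rho=e^{2t}$, and consider
\begin{equation}\label{ode}
\psi''(t)=Q\psi,\qquad Q=\ell^2+P,\qquad P=k^2\rho\,(V(\rho)+s).
\end{equation}
Let $u_\ell=e^{\ell t}(1+\cdots)/\Gamma(1+\ell)$ be the Frobenius solution at $\rho=0$; it is entire in $\ell$. Let $\psi$ be the solution on $|\arg\rho|<\pi$ with
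$$
\psi\sim\rho^{-1/2-k(c+s)/4}e^{-k\rho/2},\qquad \rho\to\infty,\quad|\arg k+\arg\rho|<\pi/2.
$$
The Jost function $f(\ell)=f(\ell,k,s)=\psi u_\ell'-\psi'u_\ell$ is holomorphic in all variables. We put
$$
r(m)=\frac{f(im)}{f(-im)},\qquad M=1+|k|\sqrt{1+|s|}.
$$

\begin{lemm}\label{ray}
Suppose that $\psi$ decays along the ray $\arg\rho=\phi$.

{\rm (i)} If $1$, $\ell^2$ and the values of $P$ on the ray lie in a sector of opening less than $\pi$, and if $\Re\ell>0$ or $\ell=0$, then $f(\ell)\ne0$.

{\rm (ii)} If $\Im P\le0$ and $\Im P\not\equiv0$ on the ray, then $f\neq0$ for $-\pi/2\le\arg\ell\le0$, and $|r(m)|\le e^{-\phi m}$ for $m>0$. With the opposite sign of $\Im P$, we have $|1/r(m)|\le e^{\phi m}$.
\end{lemm}

\begin{proof}
A zero with $\Re\ell>0$ or $\ell=0$ gives $\int(|\psi'|^2+Q|\psi|^2)\,dt=0$ along the ray, which is impossible in both cases. Let $\ell^2=-m^2$, and write $\psi\sim c_+e^{imt}+c_-e^{-imt}$ at $\rho=0$. Then $|r|=|c_-/c_+|$. If $\Im P\le0$, the flux $\Im\bar\psi\psi'$ decreases to $0$ along the ray. Its initial value $m(|c_+|^2e^{-\phi m}-|c_-|^2e^{\phi m})$ is therefore positive. The other case is analogous.
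\end{proof}

Let $s\ge0$, and use $\phi=-\arg k$ together with \eqref{eight}. We find
\begin{equation}\label{wedge}
f(\ell)\ne0\quad\text{for }|\arg\ell|\le\pi/5,\ |\arg k|\le\pi/2,
\end{equation}
and $|r(m)|^2\le e^{-\pi m}$ for $k=-i\omega$, $\omega>0$.

\begin{lemm}\label{growth}
There is an absolute constant $C_0$ such that, after multiplication of $f$ by a factor independent of $\ell$, the following holds. If the segment $[0,\ell]$ contains no zero, the integral of $|\log f|$ over it is at most $C(|\ell|+M)^{C_0}$. If, in addition, $\ell$ has distance at least $\delta$ from the zeros, the same bound holds for $|\log f(\ell)|$.
\end{lemm}

\begin{proof}
The Frobenius recursion bounds the Cauchy data of $u_\ell$ at $\rho=1/2$ by $e^{C(|\ell|+M)^2}$; near the negative integers we use the maximum principle. Normalize the Cauchy data of $\psi$ at this point to have length one. Then $f$ obeys the same bound. Since $u_{1/2}$ and $u_{-1/2}$ have a fixed non-zero Wronskian, $\max|f(\pm1/2)|\ge e^{-CM^2}$. By Jensen's formula, there are $O((L+M)^2)$ zeros in $|\ell|\le L$. Divide them out and apply the Borel--Carath\'eodory inequality.
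\end{proof}

\subsection*{WKB estimates}
We recall two facts from \cite[Chapter 6]{Ol}. They concern the case that $Q$ is a large multiple of a function which varies in a compact family.

\smallskip
\noindent(W1) Along a fixed compact path which avoids the zeros and poles of $Q$, the quantity $|Q|^{1/4}|\psi|+|Q|^{-1/4}|\psi'|$ changes at most by a factor $C\exp\int|\Re(\sqrt Q\,dt)|$.

\smallskip
\noindent(W2) Suppose that $\Re\int\sqrt Q\,dt$ increases along a path, up to a bounded error. Then the solutions normalized at its two ends are $Q^{-1/4}\exp(\pm\int\sqrt Q\,dt)$, with the corresponding derivatives, up to a relative error $O(\int|Q^{-1/4}(Q^{-1/4})''\,dt|)$.

\smallskip
Consider a path which leaves $\rho=0$ along a ray or a spiral with $\sqrt Q\to\ell$, and which ends along a ray where $\sqrt Q\sim k\rho$ and $\psi$ decays. It may cross $(-1,0)$, since $u_\ell$ is an eigenvector of the monodromy at $0$, but not $(-\infty,-1]$. We call it {\em progressive} if it avoids the zeros of $Q$ and $\Re(\sqrt Q\,dt)\ge\delta|\sqrt Q\,dt|$. For $\ell\ne0$, this is an open condition on the coefficients of $Q$. By (W2), it implies $f\ne0$ for all large multiples of $Q$.

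The beginning of such a path will often be chosen as follows. Let $\zeta=\ell^{-1}\int\sqrt Q\,dt$. We say that $Q$ {\em has a loop} if the closed curves $\Re\zeta=\text{const}$ around $\rho=0$ fill a disc whose boundary contains exactly one zero of $Q$, and this zero is simple. The property is stable under perturbation, because the period of $\zeta$ is always $\pi i$. Normalize $\zeta$ so that the boundary is the segment $[-\pi i/2,\pi i/2]$. For $|\chi|<\pi/2$, the {\em exit line} $\zeta\in e^{-i\chi}\R$ spirals out of the origin and leaves the disc. It is progressive if $|\arg\ell-\chi|<\pi/2$.

\begin{lemm}\label{small}
Let $(k,s)$ vary in a family. Suppose that, for $\ell=0$, a fixed path which starts along a ray is uniformly progressive, and that $|P|\ge\delta M^2|\rho|$ and $|P'|+|P''|\le C|P|$ on it. Then there is $\delta_1>0$ with the following property. For each $\eta>0$ and all large $M$, we have $f(\ell)\ne0$ if $|\ell|\le\delta_1M$ and either $|\ell|\le1$ or $|\arg\ell|\le\pi-\eta$.
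\end{lemm}

\begin{proof}
Near the origin, $Q=\ell^2+x^2(1+O(\rho))$ with $x=k\sqrt{(V(0)+s)\rho}$. If $X$ is a large constant, (W2) applies to $\psi$ on the part of the path where $|x|\ge X(1+|\ell|)$.

Let $\ell$ be bounded and $M\to\infty$. Then, after normalization, $u_\ell$ and $\psi$ converge to the Bessel functions $I_\ell(x)$ and $K_\ell(x)$. These are linearly independent.

Let $\ell$ be large and $|\ell|\le\delta_1M$. On bounded sets of $x/\ell$, the function $Q/\ell^2$ is close to $1+x^2/\ell^2$, which has a loop. Follow the exit line with $\chi=\frac12\arg\ell$ until $|x/\ell|$ is a large constant. There $\sqrt Q\,dt\approx dx$ and $\arg x\approx\chi$. A straight segment in the $x$-plane to a distant point of the initial ray completes a progressive path. The error in (W2) is $O_\eta(1/|\ell|)$.
\end{proof}

For $s\ge0$ and $-\pi/2-\delta\le\arg k\le\delta$, the lemma applies with the ray $\arg\rho=\pi/4$, uniformly in $s$.

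\subsection*{The spectral density}
Fix $\gamma_1\in(\gamma,\pi)$. A {\em weight} is an even entire function $w$, real on $\R$, with $|w(\ell)|\le\|w\|\,|\ell|^2e^{\gamma_1|\ell|}$ for a finite constant $\|w\|$. Since $2\pi\sin(\pi/5)>\pi$, we may define
\begin{equation}\label{Psi}
\Psi(k)=\sum_\pm\int_0^{e^{\pm i\pi/5}\infty}\frac{w(\ell)\log f(\ell)}{e^{\mp2\pi i\ell}-1}\,d\ell.
\end{equation}
As $w$ is even, adding a constant to $\log f$ does not change $\Psi$. Let
$$
R=\frac{r(m)|_{k=-i\omega}}{r(m)|_{k=i\omega}},\qquad R_0=e^{-2\pi m},\qquad \sn=\frac1{e^{2\pi m}-1},
$$
and
\begin{equation}\label{G}
G_w(\omega,s)=\frac12\int_0^\infty w(im)\Big(\log\frac{1-R_0}{1-R}+\sn\log R_0\Big)dm+\frac i2\big(\Psi(-i\omega)-\Psi(i\omega)\big).
\end{equation}

Let $\omega>0$, $s\ge0$ and $k=-i\omega$. Then $R=|r|^2\le e^{-\pi m}$, and the last term of \eqref{G} is $\Re(i\Psi(-i\omega))$. The flux $\Im\bar\psi\psi'$ equals $\omega$ on $\rho>0$. It is also constant on the upper side of $(-1,0)$; we denote its value there by $\omega J$. Expressing both fluxes by $c_\pm$, we obtain
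\begin{equation}\label{RJ}
R=\frac{e^{-\pi m}-J}{e^{\pi m}-J},\qquad |R-R_0|\le e^{-\pi m}|J|.
\end{equation}
Hence the relative entropy
$$
\cE=\log\frac{1-R_0}{1-R}-\sn\log\frac R{R_0}=(1+\sn)\log(1-e^{-\pi m}J)-\sn\log(1-e^{\pi m}J)
$$
has no term linear in $J$, and
\begin{equation}\label{EJ}
|\cE|\le C(1+1/m)J^2\qquad\text{if }e^{\pi m}|J|\le1/2.
\end{equation}

To estimate $J$, let $m=O(M)$ and put $\Xi=\int\sqrt{-Q}\,dt$, real and increasing on $\rho>0$. Applying (W2) on vertical lines, we see that $|\psi|\sim\omega^{1/2}|Q|^{-1/4}e^{-\Im\Xi}$ far out in the first quadrant. Thus, for any fixed path from such a point $\rho'$ to $(-1,0)$ in the upper half plane which avoids the zeros of $Q$, (W1) gives
\begin{equation}\label{Jpath}
|J|\le C\exp\Big(-2\Im\Xi(\rho')+2\int|\Im d\Xi|\Big).
\end{equation}

\begin{lemm}\label{decay}
For $\omega>0$ and $s\ge0$, we have $|G_w(\omega,s)|\le C\|w\|e^{-\delta M}$.
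\end{lemm}

\begin{proof}
For bounded $M$, this follows from Lemma \ref{growth}. Let $M$ be large. By Lemma \ref{small}, inside a disc $|\ell|\le\delta_2M$ we can move the rays in \eqref{Psi} to the imaginary axis. By Lemma \ref{growth},
\begin{equation}\label{Psi-axis}
\Psi(-i\omega)=i\int_0^{\delta_2M}w(im)\,\sn\log r\,dm+O(\|w\|e^{-\delta M}).
\end{equation}
So $G_w=\frac12\int_0^{\delta_2M}w(im)\cE\,dm+O(\|w\|e^{-\delta M})$. For $m=0$ and small $\delta_3$, the curve $\Im\Xi=\delta_3M$ runs along the positive axis and ends on $(-1,0)$. Using this path in \eqref{Jpath}, we get $|J|\le Ce^{-\delta_3M}$ for $m\le\delta_2M$, if $\delta_2$ is small enough. The estimates are uniform in $s$, since $P/M^2$ varies in a compact family. Now apply \eqref{EJ}.
\end{proof}

Let $b_{p,q}(\tau)$ be the coefficient of $t^{q/2}$ in the expansion of $\Tr e^{t\Delta-\tau V(|x|^2)}$ on $\R^p$, and let
$$
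A_{p,q}(s)=(-1)^N\int_0^\infty\tau^{q/2-1}e^{-s\tau}b_{p,q}(\tau)\,d\tau.
$$
By \eqref{LN},
\begin{equation}\label{PhiA}
\int_0^\infty s^{q/2-1}A_{p,q}(s)\,ds=\Gamma(q/2)(4\pi)^{-p/2}\,\Phi_{p,q}.
\end{equation}
Finally, we introduce the weights
$$
w_p(\ell)=\frac2{(p-2)!}\prod_{a=0}^{p/2-2}(a^2-\ell^2).
$$

\begin{prop}\label{trace}
For $s>0$, we have $A_{p,q}(s)=\frac2\pi\int_0^\infty\omega^{q-1}G_{w_p}(\omega,s)\,d\omega$.
\end{prop}

\begin{proof}
On spherical harmonics of degree $\ell-p/2+1$, the equation $(-\Delta+k^2(V+s))u=0$ becomes \eqref{ode}. The multiplicity is $(-1)^{p/2-1}w_p(\ell)$. As a function of $s$, $f$ is entire of finite order, and its zeros are given by the radial eigenvalues. Hence, for large $K$,
$$
Z(k):=\sum_{\ell\ge1}w_p(\ell)\,\partial_s^K\log f(\ell)=(-1)^{K+p/2}(K-1)!\,\Tr(-k^{-2}\Delta+V+s)^{-K}.
$$
After the rotation $x\mapsto e^{-i\arg k/2}x$, the operator has the semiclassical symbol $e^{-i\arg k}(|\xi|^2+|x|^2)+V_0+s$. By \eqref{eight}, this is globally elliptic and has positive real part for $|\arg k|\le\pi/2$. So, uniformly in this half plane, $Z$ is bounded as $k\to0$ and has an expansion in even powers of $k$ as $k\to\infty$ (see \cite{Ro}). The coefficient of $k^{-q}$ is $(-1)^{q/2}\partial_s^KA_{p,q}$. Integrating $k^{q-1}Z(k)$ over the boundary of a large half disc, we find
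\begin{equation}\label{disp}
\partial_s^KA_{p,q}=-\frac2\pi\int_0^\infty\omega^{q-1}\Im Z(-i\omega)\,d\omega.
\end{equation}

Fix $k=-i\omega$. By Lemma \ref{ray} and \eqref{wedge}, $f$ has no zeros in $-\pi/2\le\arg\ell\le\pi/5$. For large $\ell$ in this sector and complex $s$ with $|s|\le|\ell|^{1/2}$, (W2) applies on the ray $\arg\rho=\pi/4$. It gives $f\neq0$ and $\log f=O(|\ell|^2)$. Thus $\partial_s^K\log f=O(|\ell|^{2-K/2})$. The Abel--Plana formula, followed by a rotation of the path, yields
$$
Z(-i\omega)=\int_0^{-i\infty}w_p(\ell)\,\partial_s^K\log f(\ell)\,d\ell+\partial_s^K\Psi(-i\omega).
$$
Since the flux equals $\omega$, the product $(1-R)|f(-im)|^2$ does not depend on $s$. Therefore $-\Im Z(-i\omega)=\partial_s^KG_{w_p}$. By \eqref{disp}, the two sides of the assertion differ by a polynomial in $s$. Both tend to $0$ as $s\to\infty$, the right-hand side by Lemma \ref{decay}.
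\end{proof}

\section{Proof of Theorem \ref{flat}}\label{s-flat}

Let $z=2\sin(\gamma/2)$, and fix an integer $j>C_0+1$. From the classical expansion $2\cos\gamma\ell=2+\sum_pz^{p-2}w_p(\ell)$, we obtain the weight
\begin{equation}\label{w}
w(\ell)=\sum_p(p-2)^jz^{p-2}w_p(\ell)=\Pi(\ell)e^{i\gamma\ell}+\Pi(-\ell)e^{-i\gamma\ell},
\end{equation}
where $\Pi$ is a polynomial of degree exactly $j$. The same expansion for $\gamma_1$ shows that $\|w_p\|\le C(2\sin(\gamma_1/2))^{-p}$, so the series converges in norm. We write $G=G_w$ and define
$$
\cF(y)=\sum_q\frac{y^{q-1}}{(q-1)!}\sum_p(p-2)^jz^{p-2}\int_0^\infty s^{q/2-1}A_{p,q}(s)\,ds.
$$
Let $\cF_S$ be the same series with the integrals taken over $s\ge S$.

\begin{lemm}\label{tail}
For all large $S$, the series $\cF_S$ converges absolutely for $|y|\le y_*$.
\end{lemm}

\begin{proof}
Insert $(1+\rho)^{-2}=\int_0^\infty l\,e^{-l(1+\rho)}dl$ into the Dyson series. Each term is a Gaussian integral, and
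$$
\Tr e^{t\Delta-\tau V}=e^{-\tau c}\sum_{a\ge0}\frac{(-\tau B)^a}{a!}\int D_\mu(t)^{-p/2}\prod_{i=1}^al_ie^{-l_i}\,dl_i\,du_i.
$$
Here $\mu=\tau\,du+\sum l_i\delta_{u_i}$ is a measure on $\R/\mathbb Z$ of mass $|\mu|$, and $D_\mu(t)+2$ is the trace of the monodromy of $x''=4t\mu x$. By Floquet theory (see \cite{MW}),
$$
D_\mu(-T/|\mu|)=-4T\prod_i(1-T/T_i')=-4+4\prod_i(1-T/T_i),
$$
where $0<T_1\le T_2<T_1'\le\cdots$. The linear terms show that $\sum1/T_i=1$. In particular, $T_i\ge i$. For $T_2\le T\le3$, the inequality between the geometric and the arithmetic mean gives
$$
4+D_\mu(-T/|\mu|)\le4(T/T_1-1)(T/T_2-1)\le(T-2)^2.
$$
Put $T_0=2.134$ and $D_0=4-(T_0-2)^2$. Then $D_0>z^2$ and $4T_0>y_*^2$. It follows that $D_\mu$ has no zero other than $0$ in the disc $|t|\le\max(T_0,T_2)/|\mu|$, and that $|D_\mu|\ge D_0$ on its boundary. So the coefficient of $t^{q/2}$ in $D_\mu^{-p/2}$ is at most $D_0^{-p/2}(|\mu|/T_0)^{q/2}$ in modulus. The first product formula bounds the Taylor remainders for $t>0$ by powers of $|\mu|$, which justifies the termwise expansion.

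For $0<\eta<1$, we have $|\mu|^{q/2}\le(q/2)!\,\eta^{-q/2}(e^{\eta|\mu|}-1)$. Summing the series, we get
$$
|b_{p,q}(\tau)|\le C\tau e^{C\tau}D_0^{-p/2}(\eta T_0)^{-q/2}(q/2)!
$$
with $C=C(\eta)$. Hence
$$
|A_{p,q}(s)|\le CD_0^{-p/2}(4\eta T_0)^{-q/2}(q+1)!\,(s-C)^{-q/2-1}\qquad\text{for }s>C.
$$
It suffices to choose $\eta$ and $S$ with $4\eta T_0(1-C/S)>y_*^2$.
\end{proof}

We fix a large $S$ and put
\begin{equation}\label{cG}
\cG(\nu)=\int_0^SG(\nu/\sqrt s,s)\,\frac{ds}s,\qquad \cL(y)=\int_0^\infty e^{y\nu}\cG(\nu)\,d\nu.
\end{equation}
By Lemma \ref{decay}, $\cL$ is holomorphic in a half plane $\Re y<\delta$. By Proposition \ref{trace},
\begin{equation}\label{FL}
\cF(y)=\cF_S(y)+\frac1\pi\big(\cL(y)-\cL(-y)\big)
\end{equation}
near $y=0$. The following two results are the core of the argument.

\begin{prop}\label{real}
$\cL$ continues analytically along the interval $[0,y_*)$.
\end{prop}

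\begin{prop}\label{complex}
$\cL$ does not continue analytically to the disc $|y|<y_*$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{flat}]
Suppose that $\Phi_{p,q}\ge0$ for all $p$ and all large $q$. By \eqref{PhiA}, all but finitely many Taylor coefficients of $\cF$ are non-negative. Pringsheim's theorem \cite[\S7.21]{Ti} says that the radius of convergence of such a series, if finite, is a singular point. By \eqref{FL}, Lemma \ref{tail} and Proposition \ref{real}, the radius is at least $y_*$. But then \eqref{FL} continues $\cL$ to the right half of the disc $|y|<y_*$, and hence to the whole disc. This contradicts Proposition \ref{complex}.
\end{proof}

\section{Proof of Proposition \ref{real}}\label{s-real}

We write $k=-i\omega$, $\nu=\omega\sqrt s$, $\lambda=1/s$ and $m=\mu\nu$. For $\ell=\pm im$, we then have
$$
Q=-\nu^2(\mu^2+W),\qquad W=\rho(1+\lambda V).
$$
The behaviour of $W$ on the negative axis is described by
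$$
F(\sigma)=-W(-\sigma)=F_0(\sigma)+\frac{\lambda B\sigma}{(1-\sigma)^2},\qquad F_0(\sigma)=\sigma(1+\lambda c-\lambda\sigma).
$$
The function $F$ increases on $(0,1)$. Indeed, $c-2\sigma+B(1+\sigma)(1-\sigma)^{-3}>0$, as one checks separately on $(0,0.39]$, $[0.39,0.6]$ and $[0.6,1)$. For $\mu\ge0$, let $\sigma_1\in[0,1)$ be the solution of $F(\sigma_1)=\mu^2$. We define
$$
I(\mu)=\int_0^1\Big[(F(\sigma)-\mu^2)_+^{1/2}-(F(1/\sigma)-\mu^2)_+^{1/2}\Big]\frac{d\sigma}\sigma
$$
and
$$
\mu_c=\frac{1+\lambda c}{2\sqrt\lambda},\qquad H_1=\frac{\pi\mu}2,\qquad H=\frac14\big(\pi\mu+\pi\mu_c+I(\mu)\big).
$$
We shall see that $H$ is the exponent which governs $J$. The next inequality is the reason for the choice \eqref{V}. It rests on the invariance of $\sigma/(1-\sigma)^2$ under $\sigma\mapsto1/\sigma$.

\begin{lemm}\label{action}
For all $\lambda>0$ and $\mu\ge0$,
$$
\cS:=4H-\gamma\mu=\pi\mu_c+I(\mu)+\epsilon\mu>y_*.
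$$
\end{lemm}

\begin{proof}
We have
$$
I(\mu)=\int_{\mu^2}^\infty\frac{\sd(E)\,dE}{2\sqrt{E-\mu^2}},\qquad
\sd(E)=\int_0^1\big(1_{F(\sigma)>E}-1_{F(1/\sigma)>E}\big)\frac{d\sigma}\sigma.
$$
Put $\varpi=e^{-\epsilon}$ and $\epsilon'=\epsilon\sqrt\varpi=0.12618\ldots$. We first claim that
\begin{equation}\label{gain}
\sd(E)\ge\epsilon\qquad\text{if }0<E\le\varpi\lambda\text{ and }\lambda\le2.4.
\end{equation}
For $0<\sigma<\varpi$, let $\sigma'=\varpi/\sigma$ and $X=\sigma+\sigma'$. Then
$$
\frac{F(\sigma')-F(\sigma)}{\lambda(\sigma'-\sigma)}=\frac1\lambda+c-X+\frac{B(1-\varpi)}{(X-1-\varpi)^2}.
$$
The right-hand side decreases in $X$. It is positive at $X=2$, since $B/(1-\varpi)>0.8$. So it vanishes at some $\sigma=\sigma_a$ with $X>2$, and $F(\sigma')\le F(\sigma)$ for $\sigma\le\sigma_a$. This gives $\sd(E)\ge\epsilon$ for $E\le F(\sigma_a)$. Computing $F(\sigma)/\sigma-F(\sigma')/\sigma'$ at $\sigma_a$, we find
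$$
F(\sigma_a)=\varpi\lambda\Big(1+\frac{B(X-2)}{(X-1-\varpi)^2}\Big)\ge\varpi\lambda,
$$
which proves \eqref{gain}. Since $\mu+(\varpi\lambda-\mu^2)_+^{1/2}\ge\sqrt{\varpi\lambda}$, the term $\epsilon\mu$ and the range $E\le\varpi\lambda$ together contribute at least $\epsilon'\sqrt\lambda$ to $\cS$.

Next, the term with $B$ drops out of the difference
$$
\Delta(\sigma):=F(1/\sigma)-F(\sigma)=(1/\sigma-\sigma)\big(1+\lambda c-\lambda(\sigma+1/\sigma)\big).
$$
Let $\lambda_1=1/(2-c)$. If $\lambda\ge\lambda_1$, then $\Delta\le0$ on $(0,1)$, so that $\sd\ge0$. For $\lambda\ge2.4$, this gives $\cS\ge\pi\mu_c>2.924$. For $\lambda_1\le\lambda\le2.4$, it gives
$$
\cS\ge\pi\mu_c+\epsilon'\sqrt\lambda\ge(\pi^2c+2\pi\epsilon')^{1/2}>2.922.
$$

Now let $\lambda<\lambda_1$. Then $F_0$ increases on $(0,1)$. The function $\Delta$ has one zero $\sigma_0\in(0,1)$; it is negative before and positive after this point, and $F_0(\sigma_0)=\lambda$.

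Suppose first that $\sigma_1\ge\sigma_0$. The integrand of $I$ is $v_+^{1/2}-(v+\Delta)_+^{1/2}$ with $v=F(\sigma)-F(\sigma_1)$. It vanishes for $\sigma<\sigma_0$. For $\Delta\ge0$, it decreases when $v$ is moved towards $0$. Replacing $v$ by $F_0(\sigma)-F_0(\sigma_1)$ is such a move. Moreover, $\mu^2\ge F_0(\sigma_1)$. Hence $\cS$ is at least the value which belongs to $B=0$ and the same $\sigma_1$. By the identity $\int_0^\infty(F_0-\mu^2)_+^{1/2}\,d\sigma/\sigma=\pi(\mu_c-\mu)$ for $\mu\le\mu_c$, this value is
$$
\cS_0(\sigma_1,\lambda)=\vartheta\sqrt{F_0(\sigma_1)}+2\int_{\sigma_1}^1\sqrt{F_0(\sigma)-F_0(\sigma_1)}\,\frac{d\sigma}\sigma.
$$

Suppose next that $\sigma_1<\sigma_0$. Then $\sd\ge0$ below $F(\sigma_0)$, and $\sd\le0$ above it. The negative part of $I(\mu)$ only grows in size if $\mu^2$ is replaced by $F(\sigma_0)$. By the previous case and \eqref{gain},
$$
\cS\ge\cS_0(\sigma_0,\lambda)-(\epsilon-\epsilon')\sqrt\lambda.
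$$

It remains to estimate $\cS_0$. For fixed $\sigma_1$, it is concave in $\lambda\in[0,\lambda_1]$, since $F_0$ is affine in $\lambda$. At $\lambda=0$ and $\sigma_1=\mu^2$, it equals
$$
\vartheta\mu+4\big(\sqrt{1-\mu^2}-\mu\arccos\mu\big)\ge4\sin(\vartheta/4)>2.9222.
$$
At $\lambda=\lambda_1$, we have $F_0=\lambda_1\sigma(2-\sigma)$, and the corresponding function $\sd$ is $\log_+(\lambda_1/E)$. So $\cS_0\ge(\pi+\epsilon')\sqrt{\lambda_1}>2.964$ there. In both cases, we conclude that
$$
\cS\ge2.9222+0.05\lambda-0.009\sqrt\lambda>2.9217.\qedhere
$$
\end{proof}

Let $\xi=\int\sqrt{\mu^2+W}\,d\rho/(2\rho)$, real and increasing on $\rho>0$. We continue $\xi$ around the origin and along the upper side of the negative axis, and normalize it by $\xi(-\sigma_1)=iH_1$. Then $(-\sigma_1,0)$ is mapped to the horizontal half line to the left of $iH_1$, and $(-1,-\sigma_1)$ to the vertical half line above it.

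\begin{lemm}\label{strip}
The inverse of $\xi$ extends holomorphically to
$$
\Sigma=\{0<\Im\xi<H\}\setminus\{\Re\xi\le0,\ \Im\xi\ge H_1\}.
$$
Its values lie in the upper half plane and avoid the zeros of $\mu^2+W$.
\end{lemm}

\begin{proof}
We push the trajectories $\Im\xi=\text{const}$ upwards from the positive axis (compare \cite{St}). Their right ends tend to $+\infty$. Their left ends tend to $0$ below the height $H_1$, and lie on $(-1,-\sigma_1)$ above it. The points $-1$ and $\infty$ are at infinite distance. So the process can only stop when a trajectory meets one of the three zeros of $\mu^2+W$ other than $-\sigma_1$. We show that this does not happen below the height $H$.

Along the upper side of the negative axis, $\Im\xi$ is constant where $F<\mu^2$. Elsewhere it changes by $\pm\frac12\sqrt{F-\mu^2}\,d\sigma/\sigma$, with the sign $+$ before the pole and $-$ just after it. A small half circle around the pole contributes only to $\Re\xi$. Along a large half circle from $+\infty$ to $-\infty$, the original branch of $\Im\xi$ gains $\pi\mu_c/2$.

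Suppose that there is a zero $\rho_*$ in the upper half plane. The two branches of $\xi$ there are $\xi$ and $2\xi(\rho_*)-\xi$. Going out along the negative axis and back over the large half circle interchanges them. Hence
$$
2\Im\xi(\rho_*)=H_1+I/2+\pi\mu_c/2=2H.
$$
A limit of trajectories in the upper half plane cannot meet the remaining real zero. Otherwise it would contain the whole real half line to the left of this zero, which contradicts the description of its ends.

Suppose now that the three zeros are real, at $1<\sigma_2\le\sigma_3\le\sigma_4$. Then $\xi$ is single-valued. The first two have a common height $H'$, and $\Im\xi$ increases on $(\sigma_3,\sigma_4)$ from $H'$ to $\pi\mu_c/2$. Hence $I/2=(H'-H_1)-(\pi\mu_c/2-H')$, that is, $H'=H$.
\end{proof}

By Lemma \ref{decay}, there is $s_1>0$ such that the range $s\le s_1$ contributes $O(e^{-y_*\nu})$ to $\cG$. So we may restrict $s$ to the compact interval $[s_1,S]$. All estimates below are uniform on it. We put $\mu_0=y_*/\vartheta$. By Lemma \ref{action},
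\begin{equation}\label{HH}
H>H_1\qquad\text{for }0\le\mu\le\mu_0.
\end{equation}

\begin{lemm}\label{wall}
There are a convex complex neighbourhood $\Omega$ of $[0,\mu_0]$ and $\eta_0>0$ with the following property. For each $\eta>0$ and all large $|\nu|$, we have $f(\pm im)\ne0$ whenever
$$
m/\nu\in\Omega,\qquad-\eta_0\le\arg\nu\le\pi/2+\eta_0,
$$
and either $|m|\le1$ or $|\arg m|\le\pi/2-\eta$.
\end{lemm}

\begin{proof}
Near $\mu=0$, this is Lemma \ref{small}. By compactness, it suffices to treat a neighbourhood, independent of $\eta$, of each point with $0<\mu\le\mu_0$ and $0\le\arg\nu\le\pi/2$. For the branch $\sqrt Q\,dt=-i\nu\,d\xi$, a path is progressive if $\xi$ moves to the right with a positive slope.

For $\ell=-im$, we take such a path which spirals out of the origin, stays close to the positive axis over a long compact range, and ends along a ray.

For $\ell=im$, note that $Q$ has a loop, by Lemma \ref{strip} and \eqref{HH}. It consists of the image of $[0,iH_1]$ and its complex conjugate. Take an exit line with $\chi$ close to $\pi/2$; it is progressive because $|\arg m|<\pi/2$. It follows the loop clockwise on the outside, passes the zero $-\sigma_1$, and continues along the lower side of $(-1,-\sigma_1)$. At a fixed height between $H_1$ and $H$, we cross this interval and enter the image of $\Sigma$. The continued branch is now $\sqrt Q\,dt=-i\nu\,d\xi$. We finish by moving to the right in $\Sigma$ with a small positive slope, and then along a ray.

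The existence of the loop and the progressiveness of the other pieces are open conditions which do not involve $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{real}]
For large $\nu>0$, define
$$
G^+(\nu)=i\Psi(-i\omega)+\int_0^{\mu_0\nu}w(im)\,\sn\log r\,dm,
$$
where $\log r(0)=0$. By \eqref{Psi-axis}, $G^+$ decays exponentially. By \eqref{G},
\begin{multline}\label{split}
G-\Re G^+=\frac12\int_0^{\mu_0\nu}w(im)\,\cE\,dm\\
+\frac12\int_{\mu_0\nu}^\infty w(im)\Big(\log\frac{1-R_0}{1-R}+\sn\log R_0\Big)dm.
\end{multline}

We apply \eqref{Jpath}, where $\Xi=\nu\xi$, along a horizontal line of $\Sigma$ just below the height $H$. If $H>H_1$, it ends on $(-1,-\sigma_1)$. Otherwise we follow it until $\rho$ is small, and then go up to the height $H_1$. This gives
$$
|J|\le\exp\big(-2\nu\min(H,2H-H_1)+o(\nu)\big),
$$
locally uniformly in $\mu\ge0$. By \eqref{EJ} and \eqref{HH}, the first integrand in \eqref{split} is at most $e^{-\nu\cS+o(\nu)}$. By \eqref{RJ}, the second is at most $e^{-\nu\min(\cS,\vartheta\mu)+o(\nu)}$ for bounded $\mu$. For large $\mu$, we use $R\le e^{-\pi m}$ and $\gamma<\pi$. By Lemma \ref{action},
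$$
G-\Re G^+=O(e^{-y_*\nu+o(\nu)}).
$$
It therefore suffices to continue the Laplace transform of $G^+$ along $(0,y_*)$. Bounded pieces of the paths of integration contribute entire functions and will be ignored.

We treat the two terms of $G^+$ separately, starting from $\Re y<0<\Im y$. Let $\eta>0$ be small. By \eqref{wedge} and Lemma \ref{growth}, the path in $\int e^{y\nu}\Psi(-i\omega)\,d\nu$ can be turned to $\arg\nu=\pi/2+\eta$. The result is holomorphic where
\begin{equation}\label{half1}
\Re\big(e^{i(\pi/2+\eta)}y\big)<0.
\end{equation}
In the second term, we first turn $\nu$ and $m$ together to the argument $\pi/2-\eta$. We then interchange the integrations. For each large $m$, the variable $\nu$ runs over a half line which starts at $m/\mu_0$. We turn each half line about its initial point to the direction $\pi/2+\eta$. For small $\eta$, Lemmas \ref{wall} and \ref{growth} show that $\log r$ stays holomorphic and polynomially bounded throughout. On the ray of $m$, we have $|w(im)\sn|\le C(1+|m|)^je^{-\vartheta\Re m}$. So the resulting integral is holomorphic where \eqref{half1} holds and
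\begin{equation}\label{half2}
\Re\big(e^{i(\pi/2-\eta)}(y-y_*)\big)<0.
\end{equation}
The conditions \eqref{half1} and \eqref{half2} define a convex open set which contains $(0,y_*)$ and meets the starting quadrant. Since the transform of $G^+$ is also holomorphic for $\Re y<\delta$, this is the desired continuation.
\end{proof}

\section{Proof of Proposition \ref{complex}}\label{s-complex}

Let $\phi_0=\arg\rho_0=150.29\ldots^\circ$. We shall continue $\cG$ to the sector $-\phi_0/2\le\arg\nu\le0$ and determine its asymptotics on the lower edge. Put
$$
s_0=-\rho_0V'(\rho_0),\qquad v(x)=V(\rho_0x)/s_0.
$$
Then $\arg s_0=\phi_0-\pi+2\epsilon_0<0$.

\begin{lemm}\label{tangent}
For $x\ge0$, we have $v(x)=1-x+(x-1)^2\kappa(x)$, where $|\kappa(x)|$ is comparable to $1/(1+x)$ and $9^\circ<\arg\kappa(x)<175^\circ$.
\end{lemm}

\begin{proof}
With $X=1+\rho_0x$ and $X_0=1+\rho_0$, the formula holds with
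$$
\kappa=\frac{-B\rho_0}{V'(\rho_0)X_0^3}\cdot\frac{2+X_0/X}{X}.
$$
The first factor has the argument $159.67\ldots^\circ$. Let $\theta=\pi-\phi_0$ and $\chi=\arg X\in[0,\phi_0)$. By the law of sines, $|X|=\sin\theta/\sin(\theta+\chi)$. Hence $|X_0/2X|\le0.51\sin(\theta+\chi)$, and
$$
|\arg(2+X_0/X)|\le0.51\min(\theta+\chi,\ \phi_0-\chi).
$$
So the argument of the second factor lies between $-\phi_0$ and $0.51\,\theta<15.2^\circ$.
\end{proof}

We call $(\omega,s)$ {\em regular} if there are rays $\arg\rho=\phi_\pm$, with $\phi_+-\phi_->\gamma$, on which the solutions $\psi$ for $k=\mp i\omega$ decay and
$$
\pm\Im\big(\omega^2\rho(V+s)\big)\ge\delta|\omega|^2|\rho|(1+|\rho|).
$$
This is an open condition which does not depend on $|\omega|$. At regular points, Lemma \ref{ray} gives $|R|\le e^{-(\phi_+-\phi_-)m}$, and it shows that $f$ has no zeros in a thin sector around $\ell\ge0$. By \eqref{w}, the rays in \eqref{Psi} may be moved into this sector. So \eqref{G} continues $G$ holomorphically. By Lemma \ref{growth},
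\begin{equation}\label{poly}
|G(\omega,s)|\le C(1+|\omega|)^{C_0}
\end{equation}
on compact sets of regular $(\arg\omega,s)$. The exponent does not depend on $j$.

Let $\alpha=-\arg\nu^2\in[0,\phi_0]$. In \eqref{cG}, we replace $[0,S]$ by the path which follows the ray $\arg s=(\alpha/\phi_0)\arg s_0$ up to $|s|=S$, and then the circular arc to $S$.

\begin{lemm}\label{regular}
If $S$ is large, then $(\nu/\sqrt s,s)$ is regular along these paths, including the limit $s=0$, except when $\alpha=\phi_0$ and $s=s_0$. At the exceptional point, only the strictness of the condition on the ray $\phi_+$ fails.
\end{lemm}

\begin{proof}
Let $\beta=-\arg\omega^2=\alpha+\arg s\in[0,\phi_0]$, and take
$$
\phi_+=\frac{\beta+\pi}2-\epsilon_0,\qquad\phi_-=\frac{\beta-\pi}2+\eta
$$
with a small $\eta>0$. By \eqref{numbers}, $\phi_+-\phi_->\gamma$. Along the paths we have $\alpha\le\phi_+$, and on their straight parts $\phi_+\le\phi_0$. We decompose
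$$
\omega^2\rho(V+s)=\omega^2\rho^2+\omega^2\rho V_0+\nu^2\rho.
$$
On the ray $\phi_-$, all three terms have arguments strictly between $-\pi$ and $0$, by \eqref{eight}.

On the arc, we increase $\phi_+$ by $\epsilon_0/2$. Then the first and the third term have arguments in a compact subset of $(0,\pi)$. The third term dominates the second if $S$ is large.

On the straight part, $\Im(\nu^2\rho)\ge0$ on the ray $\phi_+$, and $\omega^2\rho V=-|\omega\rho|^2e^{-2i\epsilon_0}V/\rho$. The harmonic function $\Im(-e^{-2i\epsilon_0}V/\rho)$ on the sector $\pi/2-\epsilon_0\le\arg\rho\le\phi_0$ is positive near $0$, near $\infty$ and on the first edge. By Lemma \ref{tangent}, it is non-negative on the second edge. So it is positive inside, which settles the case $\alpha<\phi_0$.

Finally, let $\alpha=\phi_0$ and $s=s_0/\sigma$ with $\sigma>0$. For $\rho=\rho_0x$, we have
\begin{equation}\label{edge}
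\omega^2\rho(V+s)=|\nu^2\rho_0|\,x(1+\sigma v(x)).
\end{equation}
By Lemma \ref{tangent}, the required inequality fails only at $x=1$. There the derivative of $x(1+\sigma v)$ is the real number $1-\sigma$. If $\sigma\ne1$, a slight turn of the ray restores the inequality. The same applies to $xv(x)$, which corresponds to $s=0$.
\end{proof}

For $|s|$ small, $G$ is thus holomorphic and polynomially bounded on an open sector of $\omega$ which contains all directions in question. By Lemma \ref{decay}, it decays exponentially for $\omega>0$, $s\ge0$. By the two-constants theorem in $s$ and the Phragm\'en--Lindel\"of principle in $\omega$, it decays exponentially on slightly smaller sets. So the integral defining $\cG$ converges at $s=0$. By \eqref{poly}, the complement of a neighbourhood of the exceptional point contributes $O(|\nu|^{C_0})$ to $\cG$. The same bound holds inside this neighbourhood for all terms of \eqref{G} except $\Psi(-i\omega)$.

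Near the exceptional point, put $h=|\nu^2\rho_0|^{-1/2}$ and shift $t$ so that $x=e^{2t}$. Then \eqref{ode} takes the form
$$
\cP\psi:=h^2\psi''+U\psi=E\psi,\qquad E=h^2\ell^2,\qquad U=x(a_1+a_2v(x)),
$$
with $a=(a_1,a_2)$ near $(1,1)$. For $a=(1,1)$, we have
$$
U=1-\varkappa(x-1)^2+O((x-1)^3),\qquad\varkappa=1-\kappa(1),\qquad\Im\varkappa<0.
$$
So $U$ has a critical point $t_c$ near $0$, with a critical value $E_c$ near $1$.

\begin{lemm}\label{zeros}
There is $\delta>0$ such that, for $a$ near $(1,1)$ and small $h$, the zeros of $f$ with $|\arg\ell|\le\delta$ satisfy $|E-1|<1/2$ and
$$
\Im(E-E_c)\ge\delta\max(h,|E-E_c|).
$$
For each $L\ge1$, at most $CL$ of them satisfy $|E-E_c|\le Lh$. As $h\to0$ and $a\to(1,1)$, the numbers $(E-E_c)/h$ converge, with multiplicities, to $-2\sqrt\varkappa\,(2l+1)$, $l=0,1,\dots$.
\end{lemm}

\begin{proof}
The zeros with $\Re\ell>0$ correspond, with multiplicities, to the eigenvalues of $\cP$ on $L^2(\R)$. Hence $\Re E\le\sup\Re U<\infty$.

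Let $a=(1,1)$ and $E\ge0$, $E\ne1$. By Lemma \ref{tangent}, $\Re\sqrt{E-U}>0$ on the real line, except at $t=0$ if $E<1$. There $\sqrt{E-U}=-i\sqrt{1-E}$. So the path $t=\tau+i\eta\tanh\tau$ is progressive for small $\eta>0$. By (W2), Lemma \ref{small} and compactness, the zeros in question lie in any prescribed neighbourhood of $E=1$, once $\delta$, $h$ and $a-(1,1)$ are small.

We now realize $\cP$ on the path $t=t_c+\tau+i\eta\tanh\tau$ with a fixed small $\eta$. The symbol of $\cP-E_c$ is $\mathsf p=U-E_c-\xi^2/\dot t^2$. By Lemma \ref{tangent}, $|U-E_c|\ge\delta\min(\tau^2,1)$ and
$$
\Im\mathsf p\ge\delta(\xi^2+|U-E_c|)\quad\text{for }|\tau|\le2.
$$
For a small $\chi>0$, the same lower bound holds for $\Im(e^{-i\chi}\mathsf p)$ on the whole line. Let $\cH(\psi)=\|h\psi'\|^2+\int|U-E_c||\psi|^2\,d\tau$. By the uncertainty principle, $\cH(\psi)\ge\delta h\|\psi\|^2$. Integration by parts therefore gives
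\begin{equation}\label{coercive}
\delta\,\cH(\psi)\le\Im e^{-i\chi}\langle(\cP-E_c)\psi,\psi\rangle\le|\langle(\cP-E_c)\psi,\psi\rangle|\le C\,\cH(\psi).
\end{equation}

Let $\psi$ be a normalized eigenfunction with $E$ near $E_c$. We apply \eqref{coercive} to $\psi$ times a cut-off which vanishes for $|\tau|\le1$. This shows that the region $|\tau|\ge2$ contributes $O(h^2)$ to $\cH(\psi)$. The local bound for $\Im\mathsf p$ then gives $\Im(E-E_c)\ge\delta\,\cH(\psi)$, which implies the first assertion.

Suppose that $K$ eigenvalues satisfy $|E-E_c|\le Lh$. We may assume that $Lh$ is small. Let $\psi_1,\dots,\psi_K$ be an orthonormal Schur basis of their generalized eigenspace. By \eqref{coercive}, $\sum\cH(\psi_i)\le CKLh$. Comparison with the harmonic oscillator gives $\sum\cH(\psi_i)\ge\delta K\min(Kh,1)$. Hence $K\le CL$.

The last assertion is the usual harmonic approximation (compare \cite{Sj}). After the substitution $\tau\mapsto\sqrt h\,\tau$, the coefficients of $h^{-1}(\cP-E_c)$ converge locally uniformly to those of $\partial_t^2-4\varkappa t^2$ on the line $(1+i\eta)\R$. By \eqref{coercive}, the inverses and their adjoints map bounded sequences to precompact ones as $h\to0$. So the inverses converge in norm.
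\end{proof}

\begin{proof}[Proof of Proposition \ref{complex}]
Consider points of our paths near the exceptional point. By Lemma \ref{ray}(ii), all zeros in Lemma \ref{zeros} have $\Im E>0$. We have $\Im E_c\ge0$. Indeed, $a_1=e^{i(\phi_0-\alpha)}$, and
$$
E_c=a_1+\frac{(a_2-a_1)^2}{4\varkappa}(1+o(1)),
$$
where $\Im(1/\varkappa)>0$ and $\Im(a_2-a_1)=O(\phi_0-\alpha)$. So these zeros satisfy $\Im\ell\ge\delta$.

We open the upper ray in \eqref{Psi} to a small angle which is bounded away from $0$. The new integral is $O(|\nu|^{C_0})$, by Lemma \ref{growth}. Each zero $\ell$ which is crossed contributes, up to a fixed sign,
$$
2\pi i\int_\ell^{\ell+i\infty}\frac{w(\ell')\,d\ell'}{e^{-2\pi i\ell'}-1}
=\ell^j\Big(\sum_bc_b\,e^{ib\ell}+O(he^{-\vartheta\Im\ell})\Big).
$$
Here $b$ runs through the numbers $2\pi l\pm\gamma$, $l\ge1$, the smallest of which is $\vartheta$. By \eqref{w}, the constants $c_b$ are bounded and non-zero. Together with Lemma \ref{zeros}, this shows that $\cG$ is holomorphic in the sector for large $|\nu|$, continuous up to its edges, and polynomially bounded.

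On the lower edge, $\nu=1/(h\sqrt{\rho_0})$ and $a=(1,\sigma)$, by \eqref{edge}. Put $\sigma=1+\sqrt h\,\varsigma$. For bounded $\varsigma$, the zeros are
$$
\ell=\frac1h+\frac{\varsigma^2}{8\varkappa}-\sqrt\varkappa\,(2l+1)+o(1).
$$
In general, they satisfy $\Im\ell\ge\delta(1+\varsigma^2+|E-E_c|/h)$. By the counting estimate and dominated convergence, and since $j>C_0+1$,
\begin{equation}\label{asym}
\cG(\nu)=h^{1/2-j}\Big(\sum_bC_b\,e^{ib/h}+o(1)\Big),\qquad\sum_b|C_b|<\infty.
\end{equation}
Up to a non-zero factor,
$$
C_\vartheta=\int_\R e^{i\vartheta\varsigma^2/(8\varkappa)}\,d\varsigma\;\sum_{l\ge0}e^{-i\vartheta\sqrt\varkappa(2l+1)}.
$$
This is a convergent Gaussian integral times a convergent geometric series. Hence $C_\vartheta\ne0$.

Turning the path of integration in $\cL$ to the lower edge continues $\cL$ to the half plane $\Re(y/\sqrt{\rho_0})<0$. By \eqref{asym}, at $y=-\sqrt{\rho_0}\,(\eta+i\vartheta)$ this continuation is asymptotic to a non-zero multiple of $\eta^{-j-1/2}$ as $\eta\downarrow0$. So it is unbounded near the point $-i\vartheta\sqrt{\rho_0}$. By \eqref{numbers}, this point lies in the disc $|y|<y_*$. A continuation to the disc would agree with ours on the intersection of the disc and the half plane, which is impossible.
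\end{proof}

\section{Final comments}\label{s-final}

Beckner's inequality holds in all dimensions, so the $Q$-curvature term \eqref{Qterm} always has the extremal property which Branson expected of the determinant. Theorem \ref{main} therefore says that the remaining part of the Polyakov formula can overwhelm this term. The effect is non-linear: as we saw in Section \ref{s-main}, the quadratic part of $\Lambda$ has the conjectured sign in every dimension.

The use of Pringsheim's theorem makes our argument ineffective. We have not proved that the conjecture fails in all large even dimensions, and we have no bound for the first dimension in which it fails. The gap in \eqref{numbers} is small, which suggests that the function \eqref{V} produces a negative $\Phi_{p,q}$ only when $p+q$ is very large. It remains open whether the round metric is extremal on $S^8$. For that question, the description of $Q_8$ in \cite{J8} is a natural starting point.

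\begin{thebibliography}{BCY}

\bibitem[Be]{Be} W. Beckner, {\em Sharp Sobolev inequalities on the sphere and the Moser--Trudinger inequality}, Ann. of Math. 138 (1993), 213--242.

\bibitem[B1]{B95} T. Branson, {\em Sharp inequalities, the functional determinant, and the complementary series}, Trans. Amer. Math. Soc. 347 (1995), 3671--3742.

\bibitem[B2]{B05} T. Branson, {\em $Q$-curvature and spectral invariants}, Rend. Circ. Mat. Palermo (2) Suppl. 75 (2005), 11--55.

\bibitem[BCY]{BCY} T. Branson, S.-Y. A. Chang and P. Yang, {\em Estimates and extremals for zeta function determinants on four-manifolds}, Comm. Math. Phys. 149 (1992), 241--262.

\bibitem[BG]{BG} T. Branson and A. R. Gover, {\em Origins, applications and generalisations of the $Q$-curvature}, Acta Appl. Math. 102 (2008), 131--146.

\bibitem[B\O]{BO} T. Branson and B. {\O}rsted, {\em Conformal geometry and global invariants}, Differential Geom. Appl. 1 (1991), 279--308.

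\bibitem[BF]{BF} V. S. Buslaev and L. D. Faddeev, {\em Formulas for traces for a singular Sturm--Liouville differential operator}, Soviet Math. Dokl. 1 (1960), 451--454.

\bibitem[CG]{CG} J. S. Case and A. R. Gover, {\em The GJMS operators in geometry, analysis, and physics}, arXiv:2509.16047.

\bibitem[EO]{EO} H. Elvang and T. M. Olson, {\em RG flows in $d$ dimensions, the dilaton effective action, and the $a$-theorem}, J. High Energy Phys. 03 (2013), 034.

\bibitem[GM]{GM} M. Gursky and A. Malchiodi, {\em Non-uniqueness results for critical metrics of regularized determinants in four dimensions}, Comm. Math. Phys. 315 (2012), 1--37.

\bibitem[J1]{J8} A. Juhl, {\em On Branson's $Q$-curvature of order eight}, arXiv:0912.2217.

\bibitem[J2]{J13} A. Juhl, {\em Explicit formulas for GJMS-operators and $Q$-curvatures}, Geom. Funct. Anal. 23 (2013), 1278--1370.

\bibitem[KS]{KS} R. Killip and B. Simon, {\em Sum rules for Jacobi matrices and their applications to spectral theory}, Ann. of Math. 158 (2003), 253--321.

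\bibitem[MW]{MW} W. Magnus and S. Winkler, {\em Hill's equation}, Interscience, 1966.

\bibitem[M]{Mo} N. M. M{\o}ller, {\em Extremal metrics for spectral functions of Dirac operators in even and odd dimensions}, arXiv:0705.3857.

\bibitem[M\O]{MO} N. M. M{\o}ller and B. {\O}rsted, {\em Rigidity of conformal functionals on spheres}, arXiv:0902.4067.

\bibitem[Ol]{Ol} F. W. J. Olver, {\em Asymptotics and special functions}, Academic Press, 1974.

\bibitem[On]{On} E. Onofri, {\em On the positivity of the effective action in a theory of random surfaces}, Comm. Math. Phys. 86 (1982), 321--326.

\bibitem[OPS]{OPS} B. Osgood, R. Phillips and P. Sarnak, {\em Extremals of determinants of Laplacians}, J. Funct. Anal. 80 (1988), 148--211.

\bibitem[Re]{Re} T. Regge, {\em Introduction to complex orbital momenta}, Nuovo Cimento 14 (1959), 951--976.

\bibitem[Ro]{Ro} D. Robert, {\em Autour de l'approximation semi-classique}, Birkh\"auser, 1987.

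\bibitem[Sj]{Sj} J. Sj\"ostrand, {\em Parametrices for pseudodifferential operators with multiple characteristics}, Ark. Mat. 12 (1974), 85--130.

\bibitem[St]{St} K. Strebel, {\em Quadratic differentials}, Springer, 1984.

\bibitem[T]{Ti} E. C. Titchmarsh, {\em The theory of functions}, 2nd ed., Oxford University Press, 1939.

\end{thebibliography}

\end{document}
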